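\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\M}{\operatorname{M}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title[Macroscopic dents and holes with mixed boundary conditions]{Sharp asymptotics for lozenge tilings of polygons with macroscopic dents and holes and mixed boundary conditions}
\author{Claude}
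\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider large polygons whose sides are constrained zig-zag lines or free lattice lines. They may have macroscopic dents and holes, as well as gaps of bounded size and arbitrary charge. We find the number of their lozenge tilings up to a factor $1+o(1)$. Once area and perimeter terms are removed, it is a constant multiple of the partition function of a compactified free field: a sum of exponentials of electrostatic energies, divided by the square root of the determinant of the Laplacian with mixed boundary conditions. Thus macroscopic defects interact by electrostatic and Casimir forces. We also obtain all corner exponents, and the exact error of the method of images for a macroscopic zig-zag dent in a 90 degree corner.
\end{abstract}

\maketitle

\section{Introduction}

Ciucu discovered that small gaps in a sea of dimers interact like electric charges \cite{sc}, and that their interaction with zig-zag and free boundaries follows the method of images \cite{sc}\cite{CK}\cite{rangle}. In \cite{dent} he tested this on a macroscopic defect, a dent of size $k$ in a corner with one constrained and one free side. His formulas for its correlation $\omega_c$, and for the correlation $\omega$ of the symmetrized defect in the bulk, give
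\begin{equation}
\omega_c/\omega^{1/4}\sim C\,(\sqrt3/2)^k\,k^{1/16},\qquad k\to\infty. \label{e11}
\end{equation}
The method of images accounts for the terms of order $k^2$ in the logarithms, but it misses an exponential and a power. One would like to know the law that macroscopic defects obey exactly.

In this paper we find that law for polygons bounded by constrained zig-zag lines and free lattice lines, the two kinds of boundary in Ciucu's heat flow conjecture \cite{rangle}. That conjecture concerns the motion of small gaps inside a fixed polygon. Here the polygon itself varies, and we obtain the asymptotics of the number of its tilings (Theorem \ref{tmain}). Electrostatics supplies one factor. The other is the determinant of the Laplacian to the power $-1/2$, which small gaps do not feel.

Formulas of this kind are predicted by conformal field theory; see Cardy and Peschel \cite{CP}, and \cite{All} for dimers. Kenyon \cite{Kdet} proved one for domino tilings of Temperleyan rectilinear polygons, where tilings correspond to spanning trees. Finski \cite{Fin} and Izyurov and Khristoforov \cite{IK} treated general discrete Laplacians. We know of no such correspondence for our regions. Dub\'edat \cite{Dub} handled tori, and monomers in the whole plane. Free boundaries were studied in a half-plane \cite{CK}\cite{BLQ} and in a right angle \cite{rangle}\cite{dent}. For polygons with frozen regions, a different regime, see \cite{BGG}.

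We first remove the free boundary by doubling the graph (Theorem \ref{tdouble}). This is a form of Byun's reflection principle \cite{Byun}, and we prove it by the path switching of \cite{Kuo}\cite{dent}. A maximum principle then controls the inverse Kasteleyn matrix near corners and gaps of any shape. It concerns the primitive of a product of discrete holomorphic functions, an object taken from \cite{Rus}\cite{CLR}, and we combine it with Kondrat'ev's weighted spaces \cite{Kon}. Next we compute the joint effect of moving two disjoint sides. Here we follow \cite{Dub} in varying a Cauchy--Riemann operator, and we prove a mixed boundary version of Fay's identity \cite{Fay} for the square of the Szeg\H o kernel. Finally, translation invariance shows that these joint effects determine the number of tilings up to the exponential of a quadratic polynomial.

\section{Statement of main results}

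Let $G$ be a plane bipartite graph with positive edge weights. Let $s_1,\dots,s_k$, $k\geq1$, be black vertices of degree one in cyclic order on its outer face, called \emph{terminals}. Write $\M_f(G)$ for the total weight of the matchings that cover all other vertices, and $\M$ for the total weight of perfect matchings.

Draw $G^+=G$ on the upper hemisphere, and its mirror image $G^-$, with colors reversed, on the lower one. Attach a new white vertex $\gamma_i$ to each $s_i^+$. Join a new black vertex $\beta_i$ to $\gamma_i,s_i^-,\gamma_{i+1},s_{i+1}^-$, with indices modulo $k$. The new edges have weight 1. Call the resulting plane bipartite graph $\Gamma$.

\begin{theo}\label{tdouble}
We have $\M(\Gamma)=2\M_f(G)^2$. Each edge of $G$ has the same probability as its copy in $G^+\subset\Gamma$.
\end{theo}

\begin{proof}
A perfect matching of $\Gamma$ restricts to a pair $(\mu,\nu)$ of matchings counted by $\M_f(G)$. Their superposition contains some number $j$ of disjoint paths joining terminals. Each path has one end covered by $\mu$ and one by $\nu$. The number of vertices among $\gamma_i,s_i^-$ left for the $\beta$'s is 2 at an end of the first kind, 0 at an end of the second kind, and 1 otherwise.

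If $j=0$, the pair has two extensions to $\Gamma$. If $j>0$, it has $2^j$ extensions when the two kinds of ends alternate, and none otherwise. The paths do not cross, so exactly two of the $2^j$ ways of exchanging $\mu$ and $\nu$ along paths give alternating ends, and these two are complementary. Both claims follow.
\end{proof}

Let $\xi=e^{2\pi i/3}$, and let $\Lambda=\Z+\Z\xi$ be the vertex set of the triangular lattice. Up-pointing unit triangles are black and the others are white. We identify them with their centers.

Let $P$ be a bounded connected polygonal domain whose boundary curves are simple and disjoint, have at least four sides each, and have no angle equal to $\pi$. Each side is \emph{free}, and lies on a lattice line, or \emph{constrained}, and lies on a line through points of $\Lambda$ perpendicular to a lattice line. We require that all sides of the inner curves (the \emph{holes}), and at least one outer side, be constrained. Finitely many points of $\Lambda\cap P$ are marked. Corners and marked points are called \emph{singular}.

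The unit triangles contained in $\overline P$ form a region with zig-zag boundary along the constrained sides. We may alter it within a bounded distance of each singular point. At a marked point we remove any finite set of unit triangles, a \emph{gap}; its charge $q$ is the number of black minus the number of white triangles in it. At a corner we choose any simple lattice path as boundary. Its edges may be free or constrained, except that between two constrained sides they must all be constrained. Call the result $R$, and let $\M_f(R)$ count its lozenge tilings, in which lozenges may protrude across free edges.

In suitable units, the positions of the sides and marked points form a vector $x\in\Z^d$, and $P(x)$ makes sense for real $x$. Fix a connected open cone $\mathcal U\subset\R^d$ on which $P(x)$ has constant combinatorial type. Fix the class of $x$ modulo a sufficiently divisible integer, so that the singular points move by vectors of $3\Lambda$, and use the same local shapes for all $x$. We call these regions $R(x)$ a \emph{family}. All asymptotics are for $x\in n\mathcal K$ and $n\to\infty$, where $\mathcal K\subset\mathcal U$ is any compact set.

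We assume that $R(x)$ has a tiling for large $n$. This holds, for instance, if there are no gaps and the constrained boundary follows the edges of a packing of the plane by unit hexagons.

The height function of a tiling changes along an edge with a black triangle on its left by $-2/3$ if a lozenge covers the edge, and by $1/3$ otherwise. It has monodromy $q$ around a gap, and is constant on the points of $\Lambda$ along a constrained side. The \emph{level} of that side is this constant $\mp1/4$, according as the inner normal is $\pm\xi^k$. At a corner between two constrained sides the level jumps by an amount $\kappa$ that does not depend on the tiling.

Let $D_0,\dots,D_g$ be the components of the constrained part of $\partial P$, with $D_0$ on the outer curve. Choose disjoint paths $\ell_k$ from $D_0$ to $D_k$ avoiding the singular points, and let $Y_k$ be the change of level along $\ell_k$. The vector $Y$ lies in a fixed coset $\mathcal Y$ of $\Z^g$.

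Orient $\partial P$ with $P$ on the left. For a free side set $e=1$ if the triangles of $R$ resting on it are black, and $e=-1$ otherwise. For $Y\in\R^g$ let $h_Y$ be the multivalued harmonic function, unique up to a constant, such that:
\begin{enumerate}
\item[(i)] $h_Y-\frac{q}{2\pi}\arg(z-p)$ is harmonic near each marked point $p$;
\item[(ii)] $h_Y$ is constant on each constrained side, has the jumps $\kappa$, and changes by $Y_k$ along $\ell_k$;
\item[(iii)] its normal derivative vanishes on the free sides;
\item[(iv)] it is bounded near the corners, except that at a corner $p$ of angle $\theta$ between consecutive free sides with signs $e_-,e_+$ it is $\frac{(e_--e_+)\ln3}{4\pi\theta}\ln|z-p|+O(1)$.
\end{enumerate}
Its \emph{energy} is
\[
E(Y)=\frac\pi2\int_P|\nabla h_Y|^2+\frac{\ln 3}{4}\int_{\text{free sides}}e\,dh_Y .
\]
Here we delete discs of radius $\rho$ about the singular points and take the constant term of the expansion $A\ln\rho+E+o(1)$.

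Let $\Delta_P$ be the positive Laplacian with Dirichlet conditions on the constrained sides and Neumann conditions on the free ones, and let $\det\Delta_P$ be its zeta-regularized determinant. Set
\begin{equation}
Z(P)=\frac1{\sqrt{\det\Delta_P}}\sum_{Y\in\mathcal Y}e^{-E(Y)} .
\end{equation}
Write $|P|$ for the area, and $L_z$, $L_f$ for the total lengths of the constrained and free sides.

\begin{theo}\label{tmain}
There are absolute constants $\sigma,\sigma_z,\sigma_f$ with the following property. For every family there are an integer $N$ and an $\ep>0$ such that, with $P=P(x)$,
\begin{equation}
\M_f(R(x))=C\,e^{\sigma|P|+\sigma_zL_z+\sigma_fL_f}\,Z(P)\,\bigl(1+O(n^{-\ep})\bigr),
\end{equation}
where $C>0$ depends only on the family and on $x$ modulo $N$.
\end{theo}

\begin{cor}\label{cexp}
If $x/n\to x_0\in\mathcal U$ within a class modulo $N$, then
\[
\M_f(R(x))\sim C\,Z(P(x_0))\,e^{\sigma|P|+\sigma_zL_z+\sigma_fL_f}\,n^{\sum_p\gamma_p}.
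\]
Here $\gamma_p=-q^2/4$ at a gap, while at a corner of angle $\theta$
\[
\gamma_p=\begin{cases}
\dfrac{\pi^2-\theta^2}{24\pi\theta}-\dfrac{\pi\kappa^2}{2\theta}&\text{if both sides are constrained,}\\[3mm]
\dfrac{\pi^2-\theta^2}{24\pi\theta}+\dfrac{(e_--e_+)^2\ln^23}{32\pi\theta}&\text{if both are free,}\\[3mm]
-\dfrac{\pi^2+2\theta^2}{48\pi\theta}&\text{if one is free and one constrained.}
\end{cases}
\]
\end{cor}

\begin{proof}
Dilation by $n$ multiplies $(\det\Delta_P)^{-1/2}$ by $n^{\zeta(0)}$, where $\zeta(0)$ is the constant term of the heat trace. By \cite{NRS}, a corner contributes $(\pi^2-\theta^2)/24\pi\theta$ to it if its two conditions agree, and $-(\pi^2+2\theta^2)/48\pi\theta$ if they differ. Dilation multiplies $e^{-E(Y)}$ by $n^{A}$, and $A$ is read off from (i), (ii) and (iv).
\end{proof}

\noindent{\bf Remark 1.} If only the holes and gaps are translated, the ratio of the numbers of tilings is asymptotic to the ratio of the values of $Z$. The variation of the determinant is the Casimir force on the holes. The conjugate of $h_Y$ is a steady temperature with sources at the gaps, so the other factor is of the kind conjectured in \cite{rangle}. It includes in addition sources at corners, different temperatures on the two kinds of free sides, and a sum over $Y$.

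\section{A maximum principle}

Let $G$ be the dual graph of $R$, with a path of length one or two attached across each free edge so as to end in a black terminal. Then $\M_f(G)=\M_f(R)$. If there are no free sides, let $\Gamma=G^+\sqcup G^-$.

We choose signs on $\Gamma$, at first with the holes and gaps filled in. If the upper face at $\beta_i$ has length $2k$, put $\pi_i=(-1)^{k+1}$. Give $\beta_i\gamma_{i+1}$ the sign $\pi_i$, give $\beta_is^-_{i+1}$ the sign $-\pi_i$, and give all other edges the sign $+$. Every face then satisfies Kasteleyn's condition. For each removed triangle, reverse the signs along a symmetric cut from it to its mirror image. Such a cut crosses the equator by reversing one $\pi_i$; with no free sides it ends on the outer faces.

Now a cycle of length $2k$ enclosing $l$ vertices has sign $(-1)^{k+l+1}$. The signed, weighted adjacency matrix $K$, which maps functions on black vertices to functions on white ones, satisfies $|\det K|=\M(\Gamma)$ \cite{Kas}. We suppress the cuts by regarding functions as two-valued.

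A black function on $\Gamma$ is a function $f$ on all of $G$ together with the values $f(\beta_i)$. Let $u_i$ and $v_i$ be the values at $s_i$ and at its neighbor. Then $Kf=0$ says that $f$ sums to zero around each non-terminal vertex, and that
\begin{equation}
u_i+v_i=-2f(\beta_i)=\pi_i(u_{i+1}-v_{i+1}). \label{eseam}
\end{equation}
Let $f^*$ be the white function equal to $f$ on $G^-$, to $-f$ on $G^+$, and to $v_i$ at $\gamma_i$. The equation $K^Tf^*=0$ reduces to the same system. So everything we prove for $K$ holds also for $K^T$. We call $f$ a \emph{solution} where these equations hold. Lattice functions are real, and $\|\cdot\|$ is the $\ell^2$ norm.

Given a black solution $f$ and a white solution $g$, the flow $K(w,b)f(b)g(w)$ from $b$ to $w$ has no divergence. It is therefore the increment of a function $H$ on the faces of the filled graph.

\begin{lem}\label{lmax}
Suppose that $\Gamma$ has a perfect matching, and that $f$ and $g$ are solutions on one side of a simple closed dual path. On that side, $H$ lies between its minimum and its maximum on the path.
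\end{lem}

\begin{proof}
Otherwise the boundary of a level set of $H$ contains a cycle, on that side, along which the flow circulates strictly in one direction. Such a cycle persists when we replace the nonzero entries of $K$, $Kf$ and $K^Tg$ by nearby algebraically independent numbers.

Fix a perfect matching $\mu$. Orient its edges from white to black, and all others from black to white. By Cramer's rule, $f(b)\ne0$ now holds exactly when $\Gamma\setminus\{b,w\}$ has a perfect matching for some $w$ in the support of $Kf$, that is, when $b$ can be reached from this support. So if $bw$ is an edge and $f(b)\neq0$, then $f(\mu(w))\ne0$. The same applies to $g$. Hence if an edge carries flow, so do the edges of $\mu$ at both its ends.

Take a directed cycle of the flow with minimal interior. No edge inside it carries flow, since following the flow both ways from that edge would give a smaller cycle. Thus $\mu$ matches the interior vertices among themselves, and their number $l$ is even. If the cycle has length $2k$, the product of the flows in its direction has sign $(-1)^k(-1)^{k+l+1}=-1$, a contradiction.
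\end{proof}

\section{Solutions near sides, corners and gaps}

In this section all weights are 1. Choose a unimodular function $\chi$ on unit triangles with $\chi(b)\chi(w)=\sqrt3(b-w)$ for adjacent $b,w$. Translation by $\xi^k$ multiplies it by $\xi$ on black triangles and by $\bar\xi$ on white ones. Let $\Lambda_0$ be its period lattice.

For a pair $F=(F_1,F_2)$ of complex functions put $[F](b)=\Re\chi(b)F_1(b)$ and $[F](w)=\Re\chi(w)F_2(w)$. Up to $O(|\nabla^2F|)$,
\begin{equation}
K[F](w^+)=\sqrt3\Re\bigl(\bar\chi(w)\db F_1\bigr),\qquad K[F](b^-)=-\sqrt3\Re\bigl(\bar\chi(b)\db F_2\bigr).\label{etaylor}
\end{equation}

Let $\tau$ be the unit tangent of $\partial P$. At a constrained side, solutions vanish on the bisected triangles and extend by odd reflection. For $[F]$ this vanishing means
\begin{equation}
F_1^2\tau\in e^{2i\alpha}\R_{\geq0},\qquad F_2^2\tau\in e^{-2i\alpha}\R_{\ge0},\qquad e^{2i\alpha}:=-\bar\chi(b)^2\tau, \label{ebcz}
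\end{equation}
where $b$ is a bisected black triangle. If the side passes through $z\in\Lambda$ with inner normal $\pm\xi^k$, we can take $b=z-i\xi^k/\sqrt3$ and $\tau=\mp i\xi^k$. Then $e^{2i\alpha}$ is $\pm\chi(z-i/\sqrt3)^{-2}$ times a constant. Comparing with the definition of the level gives
\begin{equation}
e^{2i\alpha}=\text{const}\cdot e^{2\pi i\,\text{level}},\quad\text{with one constant for all sides.}\label{ephase}
\end{equation}

Along a free side, let $a_j$ be the values on the triangles resting on it, and $a'_j$ the values at their neighbors across it. The upper faces have length 10 if $e=1$ and 8 if $e=-1$. So \eqref{eseam} reads
\begin{equation}
a'_j+a'_{j+1}+e(a_{j+1}-a_j)=0.\label{efree}
\end{equation}
Since $(\xi-1)/(\xi+1)=i\sqrt3$, for constant $F$ this is equivalent to
\begin{equation}
F_2\tau=c\,\overline{F_1},\qquad c:=3^{e/2}.\label{ebcf}
\end{equation}
If $F$ satisfies \eqref{ebcz} and \eqref{ebcf}, then $[F]$ extends to the auxiliary vertices with $K[F]=O(|\nabla F|)$ along the sides.

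We say that $f_n\to F$ at scale $n$ if $f_n-[F(\cdot/n)]\to0$ in mean square on compact sets avoiding the singular points. If solutions $f_n,\tilde f_n$ converge to $F,\tilde F$, the convergence is uniform by Lemma \ref{lloc} below. The function $H/n$ of the pair $f_n,\tilde f_n^*$ then tends on the upper sheet to $\pm\frac12\Im\int F_1\tilde F_2\,dz$, because the other term of the product oscillates with period three. Likewise the flux through a symmetric curve, divided by $n$, tends to $\pm\frac12\Im\int(F_1\tilde F_2+\tilde F_1F_2)\,dz$.

\begin{lem}\label{lloc}
Let $B$ be a disc of radius $r$ such that $3B$ meets at most one side and no singular point. Let $\nabla$ denote differences along generators of $\Lambda_0$.

{\rm(a)} We have $\|\nabla f\|_B\le C(\|Kf\|_{2B}+\|f\|_{2B}/r)$.

{\rm(b)} If $r\to\infty$, $\|f\|_{2B}=O(r)$ and $\|Kf\|_{2B}\to0$, a subsequence converges on $B$ to a holomorphic pair satisfying \eqref{ebcz} and \eqref{ebcf}.

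{\rm(c)} Solutions with $\|f\|_{2B}\le r$ are uniformly bounded on $B$, and uniformly H\"older continuous at scale $r$ on each $\Lambda_0$-orbit.
\end{lem}

\begin{proof}
(a) Using a cutoff, we reduce to proving $\|\nabla f\|\le C\|Kf\|$ for finitely supported $f$ on the plane or a half-plane. On the plane the symbol of $K$ has two nondegenerate zeros, at characters trivial on $\Lambda_0$, so Plancherel's theorem applies. Odd reflection handles a constrained side.

At a free side take the Fourier transform along the side, with frequency $\vartheta\in[-\pi,\pi]$, and put $m=2\cos(\vartheta/2)$. Let $A_k$ and $A'_k$, $k\ge0$, be the transformed rows of the two colors, starting with $(a_j)$ and $(a'_j)$. Then $Kf$ controls $mA'_0+2ie\sin(\vartheta/2)A_0$ and the left sides of
\begin{align*}
\textstyle\sum|A_{k+1}+mA_k|^2&\ge\textstyle(1-m)^2\sum|A_k|^2+(m-1)|A_0|^2,\\
\textstyle\sum|A'_k+mA'_{k+1}|^2&\ge\textstyle(1-m)^2\sum|A'_k|^2+m(1-m)|A'_0|^2.
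\end{align*}
If $m\le1$, the second line controls $(1-m)|A'_0|^2$, and the boundary relation then controls $(1-m)|A_0|^2$. If $m\ge1$ we go from the first line to the second. In both cases we bound $|1-m|(\|A\|+\|A'\|)$, and hence the sums $A_k+A_{k+1}$ and $A'_k+A'_{k+1}$. These quantities bound $\nabla f$.

(b) By (a) and Rellich's theorem, a subsequence converges on each orbit, together with its traces on the side. The three limits of each color add up to zero, so they have the form $[F]$. Summation by parts and \eqref{etaylor} give $\db F=0$. The boundary conditions pass to the traces.

(c) Differences of a solution parallel to the side are solutions. Applying (a) twice bounds $f$, its first differences and its mixed second difference in rescaled $L^2$. This gives H\"older continuity of exponent $1/2$.
\end{proof}

Near a singular point $p$, the graph $\Gamma$ agrees with a fixed infinite graph $X$. Let $\zeta=z-p$ at a marked point. At a corner let $\zeta$ be a multiple of $(z-p)^{\pi/\theta}$ that is real on both sides, with $\zeta'\tau>0$. By reflection, holomorphic pairs satisfying the boundary conditions near $p$ have the following Laurent expansions.

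\smallskip
(I) \emph{A marked point, or a corner between constrained sides.} We take for $X$ the upper sheet only, so black functions correspond to $F_1$ and white ones to $F_2$. The function $F_1/\sqrt{\zeta'}$ is a series in powers $\zeta^o$ whose \emph{orders} $o$ lie in a real coset $a+\Z$. For $F_2$ they lie in $-a+\Z$.

(II) \emph{A corner between free sides.} Here $F_1/\sqrt{\zeta'}$ is a series in $\zeta^{o+i\lambda}$, with $o\in\Z$ and a fixed real $\lambda$, and $F_2/\sqrt{\zeta'}$ is a positive multiple of the conjugate series.

(III) \emph{The two ends $p,p'$ of a constrained arc.} They are linked in $\Gamma$ by a vertex $\beta$, and $X$ contains both. At each end, with the sign for which $\pm\zeta>0$ on the constrained side,
\[
F_1=e^{i\alpha}\sqrt{\zeta'}\,\Pi(\sqrt{\pm\zeta}),\qquad F_2=c\,e^{-i\alpha}\sqrt{\zeta'}\,\Pi(-\sqrt{\pm\zeta})
\]
for a real Laurent series $\Pi$. The signs at $p$ and $p'$ are opposite. Let $A_p(F)$ be $\sqrt c$ times the residue of $\Pi$.

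\smallskip
A single \emph{term} of such a series has size $|z-p|^s$, and we call $s$ its \emph{exponent}. The map $s\mapsto-1-s$ exchanges the exponents of the two colors. In (I) and (II) it sends the order $o$ to $-1-o$.

On $X$ put $\|f\|_\nu^2=\sum|f|^2\rho^{-2\nu-2}$, where $\rho$ is one plus the distance to the apex. We regard $K$ as a closed operator from $\ell^2_\nu$ to $\ell^2_{\nu-1}$, and use only values of $\nu$ that are not exponents. Cutoffs show that finitely supported functions form a core. A term $F$ of exponent $s$ is \emph{attained} if some solution on $X$ differs from $[F]$ by an element of $\ell^2_\nu$ with $\nu<s$.

Given a choice of $a$ in (I) and of a sign in (III), call a germ \emph{admissible} if: in (I), the orders of $F_1$ are at least $a$ and those of $F_2$ at least $-a$; in (II), the orders are at least 0; in (III), the exponents are at least $-1/2$ and $A_p=\pm A_{p'}$.

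\begin{prop}\label{pcone}
These choices can be made so that the following hold for both colors.

{\rm(a)} For very negative $\nu$ we have $\|f\|_\nu\le C\|Kf\|_{\nu-1}$. For large $\nu$, $K$ is onto.

{\rm(b)} Every limit at scale $r\to\infty$ of solutions on $\{\rho\le r\}$ is admissible.

{\rm(c)} Every admissible term is attained. In {\rm(III)} the term of exponent $-1/2$ is taken on both ends at once.
\end{prop}

\begin{proof}
\emph{Step 1.} For each $\nu$, the inequality in (a) holds for all $f$ vanishing on a large enough ball. If not, take $f$ supported farther and farther out with $\|f\|_\nu=1$ and $\|Kf\|^2_{\nu-1}\le\delta\to0$. Let $x_j$ and $y_j$ be the contributions of the $j$th dyadic annulus to these squared norms, and fix a small $\eta>0$. Summing over $j$ shows that for some $j$
\[
\textstyle\sum_i2^{-\eta|i-j|}(x_i+y_i/\delta)\le C_\eta x_j .
\]
Normalize $f$ on this annulus. Lemma \ref{lloc} gives a nonzero limit on the whole cone, bounded by $C\max(|z|^{\nu-\eta},|z|^{\nu+\eta})$. No exponent is that close to $\nu$, a contradiction.

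It follows that $K$ has finite-dimensional kernel and closed range. Its range is the annihilator of the kernel of $K^T$ in $\ell^2_{-1-\nu}$.

\emph{Step 2.} For very negative $\nu$ the kernels stabilize, so they consist of solutions decaying faster than every power. If $F$ is a term of exponent $s$, then $K[F]\in\ell^2_{\nu-1}$ for $\nu>s-\frac12$, and $K[F]$ is orthogonal to all rapidly decaying solutions. Thus all terms of large exponent are attained.

Let $f$ be a rapidly decaying solution, and let $g$ be a solution of the other color attaining a term on a given end. Balls of $X$ embed in $\Gamma$, so Lemma \ref{lmax} applies on large circles. It shows that the flow of $f$ and $g$ vanishes. Each distant triangle on that end has two neighbors with different values of $\chi$, and $g$ is nonzero at one of them. So $f$ has finite support. Since $K$ is invertible on $\Gamma$, we get $f=0$. This proves (a).

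\emph{Step 3.} Apply (a) to a solution cut off at radius $r$. Its root mean square at radius $r'<r$ is then at most $C(r/r')^{C}$ times that at radius $r$. So the exponents of any limit are bounded below. If the solution lies in $\ell^2_\nu$, Step 1 similarly gives the factor $C(r'/r)^\nu$ for $r'>r$. Consequently:
\begin{equation}
\parbox{0.82\textwidth}{nonzero solutions in $\ell^2_\nu$, normalized at any sequence of scales tending to infinity, have a nonzero subsequential limit whose exponents are all less than $\nu$.}\label{eblow}
\end{equation}
If $F$ and $\tilde F$ are limits along the same scales, Lemma \ref{lmax} shows that $\Im\int F_1\tilde F_2\,dz$ is bounded near $p$.

In (I), this function is also single-valued, and takes the same value on both sides of a corner. Hence the lowest orders of $F_1$ and $\tilde F_2$ have a nonnegative sum. Let $a$ be the least order of an attained black term. Then all white limits have orders at least $-a$. The order $a-1$ is not attained, so $K$ is not onto for $\nu$ just below its exponent. Thus $K^T$ has a nonzero solution in $\ell^2_{-1-\nu}$. By \eqref{eblow} it has limits of order exactly $-a$, so all black limits have orders at least $a$.

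In (II) and (III), take $\tilde F=F$. Boundedness gives orders at least 0 in (II), and exponents at least $-1/2$ in (III). In (III), conservation of flux through a curve surrounding both ends gives $A_p^2=A_{p'}^2$.

By \eqref{eblow}, $K^T$ is therefore injective for weights below all admissible exponents. By duality, $K$ is onto just below each admissible exponent, except for $-1/2$ in (III). This proves (c) apart from that case.

In that case the kernel of $K^T$ just above $-1/2$ has dimension at most one. Otherwise the limits of pairs orthonormal on large annuli would realize all values of $(A_p,A_{p'})$. Hence some nonzero pair $(A_p,A_{p'})$ is attained, and it fixes the sign. Adding this solution to the solutions in (b) shows that their limits obey the same relation.
\end{proof}

\section{The inverse Kasteleyn matrix}

From now on $P=P(x/n)$. We weight tilings by $e^{t\cdot Y}$, with $t$ in a compact subset of $\R^g$. Take the $\ell_k$ to be lattice paths with boundedly many turns, perpendicular to the sides at their ends. An edge crossing $\ell_k$ then has weight $e^{-t_k}$ if its black end is on the left, and $e^{t_k}$ otherwise. Locally this only rescales the values of solutions.

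Call a pair $F$ on $P$ \emph{admissible} if it is smooth up to the sides, satisfies \eqref{ebcz} and \eqref{ebcf}, and is an admissible germ at each singular point. It changes sign across the cuts, and is multiplied by $(e^{t_k},e^{-t_k})$ on crossing $\ell_k$ from right to left.

For admissible $F,\tilde F$, the form $(F_1\tilde F_2+\tilde F_1F_2)\,dz$ is single-valued, and real along the sides. Its integrals over small arcs around the singular points tend to zero, or cancel in pairs in case (III). So if $F$ and $\tilde F$ are holomorphic apart from interior poles,
\begin{equation}
\Re\sum\Res(F_1\tilde F_2+\tilde F_1F_2)=0.\label{egreen}
\end{equation}

We use the whole-plane inverse $K_0^{-1}$ of \cite{Kloc}\cite{Kiso}. It satisfies
\[
K_0^{-1}(b,w)=\frac1\pi\Re\frac{\chi(b)\chi(w)}{b-w}+O(|b-w|^{-2}).
\]
If $b$ is the neighbor above $w$, then $K_0^{-1}(b,w)=1/3$, and $K_0^{-1}(b+k,w)=-\sin(2\pi k/3)/\pi k$ for integers $k\neq0$.

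\begin{prop}\label{pinv}
Let $U$ be $\overline P$ with small fixed discs about the singular points removed.

{\rm(a)} We have $\|1_UK^{-1}1_U\|\le Cn$ and $\|K^{-1}\|\le n^C$.

{\rm(b)} For nonsingular $y\in P$ and $\lambda\in\C^2$ there is a unique admissible pair $F^{y,\lambda}$ that is holomorphic except for the pole $\lambda/(z-y)$. It depends continuously on $P$ and $t$.

{\rm(c)} Let $v$ be a white vertex of $\Gamma$ at $ny$, where $y\in U$ has distance $\delta$ from $\partial P$. Let $\pi\lambda=(\chi(w),0)$ if $v=w^+$, and $\pi\lambda=(0,-\chi(b))$ if $v=b^-$. Subtract from $nK^{-1}(\cdot,v)$ and from $[F^{y,\lambda}]$ their whole-plane singular parts, cut off at distance $\delta/2$ or less. The results differ by $O(n^{-\ep}\delta^{-C})$ in root mean square on $U$.
\end{prop}

\begin{proof}
(a) If $\Gamma$ has two components, work on the upper one. Suppose the first bound fails. Then there are $f_n$ with $\|f_n\|_U=n$, with $Kf_n$ supported in $U$, and with $\|Kf_n\|\to0$. By Proposition \ref{pcone}(a) and Lemma \ref{lloc}, a subsequence has a nonzero holomorphic limit. By analytic continuation and \eqref{ebcf}, the limit does not vanish identically on a given small disc $B$ of the upper sheet. Hence $\|1_BK^{-1}1_U\|/n\to\infty$.

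Transposing and repeating the argument gives white functions that are solutions outside $B$ and have a nonzero holomorphic limit $\tilde F$. It also gives $\|1_BK^{-1}1_B\|/n\to\infty$, and so black functions of the same kind with limit $F$. Apply Lemma \ref{lmax} to the exterior of $2B$. The harmonic function $\Im\int F_1\tilde F_2\,dz$ on $3B$ attains its maximum on $\overline{2B}$. Thus $F_1\tilde F_2=0$, a contradiction.

Proposition \ref{pcone}(a) now bounds $K^{-1}1_U$ by a power of $n$. The same argument for $K^T$ bounds $1_UK^{-1}$, and one more application bounds $K^{-1}$.

(b) Let $\eta$ be a smooth cutoff near $y$. The image under $K$ of $n(K^{-1}-\eta K_0^{-1})(\cdot,v)$ has norm $O(\delta^{-C})$. By (a), Lemma \ref{lloc} and Proposition \ref{pcone}(b), a subsequence of $nK^{-1}(\cdot,v)$ converges to an admissible pair with the pole stated in (c). These residues span $\C^2$ over $\R$, which gives existence. Pairing a pole-free solution with $F^{y,\lambda}$ in \eqref{egreen} shows that it vanishes. The uniform bounds and uniqueness give continuity.

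(c) Near a singular point, write $F^{y,\lambda}$ as a finite sum of admissible terms plus a remainder vanishing to high order. Replace each term by a solution attaining it. Discretize the remainder, and correct it to a solution using surjectivity for large $\nu$; the correction is $O(n^{-1/2})$ at scale $n$. We get an exact local solution within $O(n^{-\ep})$ of $[F^{y,\lambda}]$ on an annulus of radius comparable to $n$.

Near $y$, replace the pole by $nK_0^{-1}$. Elsewhere use $[F^{y,\lambda}]$, and join the pieces by cutoffs. The image of the result under $K$ differs from $n\delta_v$ by a function of norm $O(n^{-\ep}\delta^{-C})$ supported away from the singular points. Now apply (a).
\end{proof}

\section{From the inverse matrix to the free field}

Write $F^{y,\lambda}(z)=S(z,y)\lambda+S'(z,y)\bar\lambda$, with $2\times2$ matrices $S$ and $S'$. By \eqref{egreen}, $S_{22}(z,y)=-S_{11}(y,z)$, while $S_{12}$ and $S_{21}$ are antisymmetric. So $S$ is holomorphic in both variables off the diagonal. Let $J$ and $T$ be the restrictions to the diagonal of
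\[
S_{11}-\frac1{z-y}\qquad\text{and}\qquad(\partial_z-\partial_y)\Bigl(S_{11}-\frac1{z-y}\Bigr).
\]
Then $\det S$ is symmetric, and
\begin{equation}
\det S(z,y)=(z-y)^{-2}+T(y)-J(y)^2+O(z-y).\label{edet}
\end{equation}
Let $\cG$ be the Green function of $\Delta_P$, let $\cG^{\rm reg}=\cG+\frac1{2\pi}\ln|z-y|$, and put $\Phi_Y'=2\pi i\,\partial h_Y$.

\begin{prop}\label{pstress}
For $t=0$ and $x/n$ convergent, the law of $Y$ converges to the law on $\mathcal Y$ proportional to $e^{-E(Y)}$. With $\E$ denoting expectation under this law,
\begin{equation}
T=\E\bigl[(\Phi'_Y)^2\bigr]-4\pi\,\partial_z\partial_y\cG^{\rm reg}\big|_{z=y}.\label{estress}
\end{equation}
\end{prop}

For discrete Gaussian laws in domains without free boundary, see \cite{CD} and the references there.

\begin{proof}
\emph{Step 1: the mean height.} By Theorem \ref{tdouble}, an edge $bw$ has probability $K(w,b)K^{-1}(b,w)$. By Proposition \ref{pinv} and Lemma \ref{lloc}(c), in the interior this is
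\[
\tfrac13+\tfrac1{\pi n}\Re\bigl(\chi(b)\chi(w)J+\chi(b)\bar\chi(w)S'_{11}\bigr)+o(1/n).
\]
The term with $S'_{11}$ oscillates. So expected height increments converge to $\frac1\pi\Im\int J\,dz$.

Near a constrained side, $K^{-1}$ differs by $O(1/n)$ from the half-plane kernel given by odd reflection; this follows from the cutoff argument in Proposition \ref{pinv}(b). Along an inner normal $\pm\xi^k$, the reflected term contributes
\[
\mp\sum_{j\ge1\text{ odd}}\frac{\sin(2\pi j/3)}{\pi j}=\mp\frac14
\]
to the mean height. Hence the boundary values of $\frac1\pi\Im\int J\,dz$ are the limits of the expected levels. In particular $\E_tY$ converges, locally uniformly in $t$, to the vector $m(t)$ of increments of this function along the $\ell_k$.

\emph{Step 2: two symmetries.} We construct a multivalued holomorphic $\Phi$ such that $\Phi=a\ln\zeta+O(1)$ at points of type (I), $\Im\Phi\equiv\alpha$ modulo $\pi$ on the constrained sides, and $\Im\Phi/\pi$ satisfies (iii) and (iv). The first two requirements are compatible at corners, because the term of order $a$ satisfies \eqref{ebcz}. So $\Im\Phi$ solves an ordinary mixed boundary problem. If there are no free sides, its jumps and monodromies must also balance. By Riemann--Roch on the double of $P$, they do so when the boundary problem for $F_1$ has index zero. This is the case, since neither it nor its adjoint, the problem for $F_2$, has a nonzero solution.

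Cutting along the $\ell_k$ divides $P$ into simply connected pieces, each containing one free arc if there are any. By (iv) we can normalize $\Phi$ on each piece so that $|e^{2\Phi}|=1/c$ on the free sides. Let $t^0_k$ be the jump of $\Re\Phi$ from the right to the left of $\ell_k$.

For $t=t^0$, the map $F\mapsto(e^{2\Phi}F_2,e^{-2\Phi}F_1)$ preserves \eqref{ebcz}, \eqref{ebcf}, the jumps and the bounds on orders, and it negates every $A_p$. So it preserves admissibility. By uniqueness $S_{11}(z,y)=e^{2\Phi(z)-2\Phi(y)}S_{22}(z,y)$, whence $J=\Phi'$.

Step 1 now shows that $\Im\Phi/\pi$ has the monodromies $q$ and the jumps $\kappa$. So it equals $h_{Y^0}$, where $Y^0=m(t^0)$, and $Y^0\in\mathcal Y$ by \eqref{ephase}. Let $u_k=\partial h_Y/\partial Y_k$, which is 1 on $D_k$ and 0 on the other $D_j$. Stokes' formula on the cut domain gives
\[
\pi\int\nabla h_{Y^0}\cdot\nabla u_k=\int d\Re\Phi\wedge du_k=t^0_k-\frac{\ln3}4\int_{\text{free sides}}e\,du_k .
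\]
Thus $t^0=\nabla E(Y^0)$.

For $j\in\Z^g$, let $\Psi$ be holomorphic on the cut domain, with $\Im\Psi=\pi\sum j_ku_k$ and with $\Re\Psi=0$ on the free sides. By the same computation, its jumps are $E''j$, where $E''$ is the constant, positive definite Hessian of $E$. The function $e^\Psi$ takes the same value $\pm1$ at both ends of each constrained arc. So multiplication by $(e^\Psi,e^{-\Psi})$ maps pairs admissible for $t$ to pairs admissible for $t+E''j$. It adds $\Psi'$ to $J$, and therefore
\begin{equation}
m(t+E''j)=m(t)+j.\label{eshift}
\end{equation}

\emph{Step 3: the law of $Y$.} By Step 1 the Laplace transforms of $Y$ converge everywhere. So $Y$ has a limit law $\mathsf p$, whose log-Laplace transform has gradient $m$. Integrating \eqref{eshift} and comparing coefficients shows that $\mathsf p(Y)e^{E(Y)}$ is multiplied by a constant under each integer shift. Thus $\mathsf p(Y)\propto e^{b\cdot Y-E(Y)}$ for some $b$. The identity $m(\nabla E(Y^0))=Y^0$ would hold for $b=0$ by symmetry, and strict convexity allows no other $b$.

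\emph{Step 4: the determinant of $S$.} Take $F=F^{y,(\lambda,0)}$ and $\tilde F=F^{y,(0,\mu)}$. Average $F_1\tilde F_2-\tilde F_1F_2$ over $(\lambda,\mu)$ and $(i\lambda,-i\mu)$. With $v=\lambda\mu$, the result is
\[
B(z)=v\det S(z,y)+\bar v\det S'(z,y).
\]
The form $B\,dz$ is real on constrained sides and imaginary on free ones. It has a double pole at $y$ without residue. It is $O(|z-p|^{\ep-1})$ at the singular points, since in case (III) the leading terms cancel. Hence, up to a constant,
\[
\frac1\pi\Im\int^zB=-4\Im\bigl(v\,\partial_y\cG(z,y)\bigr)+\sum_ku_k(z)\,\frac1\pi\Im\int_{\ell_k}B .
\]
To find the last integrals, repeat the proof of \eqref{egreen} with $t_k$ replaced by $t_k+\delta$ in $\tilde F$ only. The two products now jump across $\ell_k$ by the factors $e^{-\delta}$ and $e^{\delta}$. Averaging as before and letting $\delta\to0$ gives $\Im\int_{\ell_k}B=2\pi\Re(v\,\partial_{t_k}J(y))$. With $\phi_k=2\pi i\,\partial u_k$, we obtain
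\begin{equation}
\det S(z,y)=-4\pi\,\partial_z\partial_y\cG+\sum_k\phi_k(z)\,\partial_{t_k}J(y).\label{efay}
\end{equation}

The forms $\phi_k\,dz$ are real on a constrained side, so the $\phi_k$ are independent over $\C$. By the symmetry of \eqref{efay}, each $\partial_{t_k}J$ lies in their span. Therefore so does $J-\Phi'_{Y^0}$. By Step 1 the coefficients are real, and comparing increments gives $J=\Phi'_{m(t)}$. So at $t=0$ we have $J=\E\Phi'_Y$, and the sum in \eqref{efay} is the covariance of $\Phi'_Y(z)$ and $\Phi'_Y(y)$. Now \eqref{edet} gives \eqref{estress}.
\end{proof}

\section{Proof of Theorem \ref{tmain}}

Set $t=0$ and $\psi(x)=\ln\M_f(R(x))-\ln Z(P(x))$. Let $\Delta_i$ denote a difference in the coordinate $x_i$, within the family, with step at most $\delta n$. Here $\delta=\delta(\mathcal K)$ is small. Each coordinate belongs to an \emph{object}, which is a closed side or a marked point.

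\begin{prop}\label{pmixed}
If $x_1$ and $x_2$ belong to disjoint objects, then $\Delta_1\Delta_2\psi=O(n^{-\ep})$.
\end{prop}

\begin{proof}
\emph{Step 1: an exact formula.} Enclose the two moving objects in well separated neighborhoods, called zones 1 and 2. The steps are sufficiently divisible, so no signs change outside the zones. After adding isolated edges, we can write the four Kasteleyn matrices as $K_{ij}=K+iV_1+jV_2$, with $i,j\in\{0,1\}$. The rows of $V_k$ lie in zone $k$. Its columns lie there or at the vertices $\beta$ of case (III) attached to that zone.

Put $W_1=K_{10}^{-1}-K^{-1}$ and $W_2=K_{01}^{-1}-K^{-1}$. The identity $I+a+b=(I+a)(I+b)-ab$ gives
\begin{equation}
\frac{\det K_{11}\det K_{00}}{\det K_{10}\det K_{01}}=\det(I-W_1KW_2K).\label{ecross}
\end{equation}
The absolute value of the left side is $\exp(2\Delta_1\Delta_2\ln\M_f)$.

Since $W_1K=-K_{10}^{-1}V_1$, the function $W_1Kf$ depends only on the values of $f$ at the columns of $V_1$. Let $f$ be a solution outside zone 2, as every column of $W_2$ is. We may replace it by $E_1f=\eta f$, where $\eta$ is a smooth cutoff around zone 1 that is constant near each singular point.

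One correction is needed if zone 1 contains an end $p$ of a constrained arc but not the other end $p'$. Let $\varphi$ be the solution on $X$ attaining the exponent $-1/2$. We continue $E_1f$ through $\beta$ by $(f(\beta)/\varphi(\beta))\varphi$, cut off on an annulus about $p'$. The flux of the pair $f,\varphi^*$ through an annulus about $p$ is a fixed multiple of $f(\beta)$. For $f=\varphi$ this flux is a nonzero multiple of $A_p(\varphi)^2$. So $\varphi(\beta)\ne0$, and $f(\beta)/\varphi(\beta)$ is the ratio of the two fluxes, which we compute with a smooth cutoff about $p$.

Thus $KE_1f=L_1f$, where $L_1$ is a commutator with a cutoff plus finitely many terms of rank one, all supported away from the singular points. Define $L_2$ in the same way. Then \eqref{ecross} equals $\det(I-W_1L_1W_2L_2)$.

\emph{Step 2: the limit.} Put $\cS u=\frac1\pi\int F^{y,u(y)}\,dA(y)$. The proof of \eqref{egreen} gives $\cS\db F=F$ for every admissible $F$. Let $\cW_1,\cW_2$ be the corresponding differences of the operators $\cS$. Let $\cL_k=\db E_k$, where $E_k$ is defined as above with the coefficient $A_p(F)/A_p(\varphi)$. Note that $E_kF$ is admissible.

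The entries of $W_k$ that occur lie outside zone $k$, where $W_k$ is a solution in both variables. By Proposition \ref{pinv}(a) and Lemma \ref{lloc}(c), $nW_k$ is bounded there, and H\"older continuous on orbits up to the sides. Use Proposition \ref{pinv}(c) at distance from the boundary at least a small negative power of $n$, and H\"older continuity closer in. This shows that $nW_k$ is uniformly within $O(n^{-\ep})$ of its continuous counterpart, for a smaller $\ep$.

Each $W_kL_k$ has entries $O(n^{-2})$ on the $O(n^2)$ relevant indices. The trace of $(W_1L_1W_2L_2)^j$ is a Riemann sum. By \eqref{etaylor}, it is within $C^jn^{-\ep}$ of the real trace of $(\cW_1\cL_1\cW_2\cL_2)^j$. The constants match because each color has density $2/\sqrt3$, and $\chi\Re(\bar\chi u)$ has average $u/2$.

Hence $\det(I-\lambda W_1L_1W_2L_2)$ approaches the corresponding Fredholm determinant at a power rate for small $\lambda$. By Hadamard's inequality both are bounded for $|\lambda|\le2$, so the three circles theorem gives a power rate at $\lambda=1$. The reciprocal of \eqref{ecross} has the same form and is also bounded. Therefore
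\begin{equation}
\Delta_1\Delta_2\ln\M_f=\tfrac12\ln|\det(I-\cW_1\cL_1\cW_2\cL_2)|+O(n^{-\ep}).\label{efred}
\end{equation}

\emph{Step 3: variation of the limit.} Let $s$ be the rescaled displacement of object 1. The main term of \eqref{efred} is additive under successive displacements, being a limit of additive quantities. So is $\Delta_1\Delta_2\ln Z$. It is therefore enough to compare their derivatives at $s=0$.

Realize the displacement by maps $z\mapsto z+sv(z)$ taking sides to sides, where $v$ is smooth, supported in zone 1, and constant near each singular point. Put $\mu=\db v$. Composition with this map preserves admissibility, and it turns a holomorphic $F$ into a pair whose $\db$ is $s\mu\,\partial F(z+sv)$. Applying $\cS$ and using continuity in $P$, we get $\cW_1=s\,\cS\mu\partial\cS+o(s)$ for the kernels outside zone 1.

On zone 1 we have $\cS\cL_1F=E_1F=F$. If $u$ is supported in zone 1, then $\cS u-E_2\cS u$ vanishes on zone 2, so it is admissible for both positions of object 2. Hence $\cW_2$ annihilates its $\db$, that is, $\cW_2\cL_2\cS u=\cW_2u$. The derivative of the main term of \eqref{efred} is therefore
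\begin{equation}
-\tfrac12\Tr(\mu\partial\,\cS\cL_1\cW_2\cL_2\cS)=-\tfrac12\Tr(\mu\partial\cW_2)=-\frac1\pi\Re\int\mu\,\Delta_2T.\label{efer}
\end{equation}

\emph{Step 4: variation of $Z$.} Transport a real function $u$ by the same maps. Its Dirichlet integral has derivative $\mathsf a(u)=-8\Re\int\mu(\partial u)^2$, and its squared $L^2$ norm has derivative $\mathsf b(u)=\int u^2\operatorname{div}v$. Conditions (iii) and (iv) say that $h_Y$ minimizes the energy among functions with the same singularities and constrained boundary values. The boundary term of the energy is unchanged by transport. So
\[
\frac{d}{ds}E(Y)=\frac\pi2\,\mathsf a(h_Y)=\frac1\pi\Re\int\mu\,(\Phi'_Y)^2 .
\]
An eigenvalue $\lambda$ of $\Delta_P$ with unit eigenfunction $u$ has derivative $\mathsf a(u)-\lambda\mathsf b(u)$. Thus the heat trace at time $r$ has derivative $-r(\mathsf a+\partial_r\mathsf b)(k_r)$, where the forms are applied to the heat kernel $k_r$. By locality of heat kernels, $\Delta_2k_r$ and its derivatives vanish to all orders as $r\to0$ on the support of $\nabla v$. No regularization is then needed, and
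\[
\frac{d}{ds}\Delta_2\ln\det\Delta_P=\int_0^\infty(\mathsf a+\partial_r\mathsf b)(\Delta_2k_r)\,dr=-8\Re\int\mu\,\partial_z\partial_y\Delta_2\cG\big|_{z=y}.
\]
By \eqref{estress}, the derivative of $\Delta_2\ln Z$ equals \eqref{efer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
\emph{Step 1: all third differences are small.} Let $x_i,x_j$ belong to two adjacent sides, or to the same marked point. Every other object is disjoint from at least one of their objects, since boundary curves have at least four sides. By Proposition \ref{pmixed}, $\Delta_i\Delta_j\psi$ changes by $O(n^{-\ep})$ when any other coordinate moves.

A step in $x_i$ that is a multiple of a suitable $N$ is a translation of the whole region, followed by steps in coordinates other than $x_i,x_j$. Translations preserve $\psi$. So $\Delta_i\Delta_i\Delta_j\psi=O(n^{-\ep})$. The same argument, applied now to $\Delta_i\Delta_i\psi$, gives $\Delta_i\Delta_i\Delta_i\psi=O(n^{-\ep})$. Every remaining third difference involves two disjoint objects.

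\emph{Step 2: $\psi$ is nearly quadratic.} Identify a class modulo $N$ with $\Z^d$, and enlarge $\mathcal K$ to be connected with nonempty interior. Consider dyadic cubes $I$ meeting the cone over $\mathcal K$, of side $2^j\ge1$ at most a small multiple of their distance $r_I$ from the origin.

A function on a finite rectangular grid whose third differences vanish is a quadratic polynomial. So there is a quadratic polynomial $Q_I$ within $O(r_I^{-\ep})$ of $\psi$ on $9I\cap2^j\Z^d$. If $I$ and $I'$ touch and their sides differ by a factor at most 2, these grids share a $3\times\dots\times3$ block. Hence $Q_I-Q_{I'}=O(r_I^{-\ep})$ on any fixed dilate of $I$.

Join the unit cube at $x$ to a cube of side comparable to $n$ by $O(\ln n)$ such steps. Continue to infinity through cubes of side comparable to $r_I$, with boundedly many steps for each doubling of $r_I$. The polynomials converge. Their limit $Q$ is independent of $x$, because two chains can be linked in boundedly many steps at each large scale. Summing the errors gives
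\[
\psi(x)=Q(x)+O(n^{-\ep}\ln n).
\]

\emph{Step 3: identification of $Q$.} At most $C(n^2s^2+\ln n)$ singular values of $K$ are less than $s$. To see this for small $s$, put $r=\min(\rho,1/s)$, where $\rho$ is one plus the distance to the singular points. Cover $R$ by that many cells, each of diameter a small fixed multiple of $r$. Suppose that $f$ vanishes on large fixed balls about the singular points, and has mean zero on each orbit in each cell. Lemma \ref{lloc}(a) and Poincar\'e's inequality then give $\|Kf\|\ge\|f/r\|\ge s\|f\|$, and the min-max principle proves the claim.

By Proposition \ref{pinv}(a), all singular values exceed $n^{-C}$. It follows that
\[
\ln\det(K^TK)=\ln\det(K^TK+n^{-3/2})+O(n^{1/2}\ln n).
\]
By Bernstein's theorem, $\ln(\lambda^2+n^{-3/2})$ is approximated on a bounded interval by an even polynomial of degree at most $n^{4/5}$, with error smaller than every power of $n$. A diagonal entry of the corresponding polynomial in $K^TK$ depends only on a ball of radius $O(n^{4/5})$ in $\Gamma$.

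Sum these entries over the bulk, the sides and the singular points. Average with the same sum for $R$ rotated by $180^\circ$, which exchanges the two kinds of free sides. For $x\in n\mathcal K$ and $P=P(x)$ we get
\[
\ln\M_f(R(x))=\sigma_n|P|+b_nL_z+b'_nL_f+c_n+O(n^{1/2}\ln n).
\]
Here $c_n$ does not depend on $x$, and $\sigma_n,b_n,b'_n$ do not even depend on the family. The Fourier integral for $\sigma_n$ gives $\sigma_n=\sigma+O(n^{-3/2}\ln n)$, where $\sigma$ is $2/\sqrt3$ times the mean of $\ln|1+z+w|$ over the unit torus.

Since $\ln Z=O(\ln n)$, the polynomial $Q-\sigma|P|$ is affine, and its linear part is the limit of $b_nL_z+b'_nL_f$. For rectangles $L_z$ and $L_f$ are independent, so $b_n$ and $b'_n$ have limits $\sigma_z$ and $\sigma_f$. Hence $Q=\sigma|P|+\sigma_zL_z+\sigma_fL_f+\ln C$ for every family.
\end{proof}

\section{Asymptotics --- a dent in a corner with mixed boundary}

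Let $P$ lie in a quadrant with vertex in $\Lambda$, and meet its boundary in one free and one constrained side that share this vertex. Let all other sides be constrained. Form $P'$ by removing from this corner a dent bounded by constrained sides. The dent takes lengths $l_f$ and $l_z$ from the two sides, and creates on them corners of angles $\theta_f$ and $\theta_z$.

Let $\hat P$ and $\hat P'$ be the unions of $P$ and $P'$ with their three mirror images, so that the dent becomes a hole. Choose the local shapes in $\hat P$ and $\hat P'$ symmetrically, and keep the same shapes at corresponding corners. Assume that each polygon belongs to a family as in Section 2. Dilate by $n$, a multiple of a suitable fixed integer, and denote the regions by $R_n,R_n',\hat R_n,\hat R'_n$. In analogy with \cite{dent}, put
\[
\omega_c=\M_f(R'_n)/\M_f(R_n),\qquad\omega=\M(\hat R'_n)/\M(\hat R_n).
\]

\begin{cor}\label{cdent}
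Let $\kappa$ and $\hat\kappa$ be the jumps of level in $P'$ and $\hat P'$ at the point where the dent meets the constrained side. Then $\omega_c/\omega^{1/4}\sim C\,e^{-(\sigma_fl_f+\sigma_zl_z)n}\,n^{\gamma}$, where
\[
\gamma=\frac1{16}+\frac{\pi}{32}\Bigl(\frac1{\theta_z}-\frac1{\theta_f}\Bigr)+\frac{\pi(\hat\kappa^2-4\kappa^2)}{8\theta_z}.
\]
\end{cor}

\begin{proof}
Apply Corollary \ref{cexp} to the four regions. The areas, the sides of the dent and its corners off the axes all cancel. Removing the mixed right angle contributes $1/16$ to $\gamma$. We must add the exponents of the two new corners of $P'$ on the axes, and subtract half of those of the corresponding corners of $\hat P'$. The latter have angles $2\theta_f$ and $2\theta_z$. Their jumps are 0 and $\hat\kappa$, since reflection in a lattice line preserves levels.
\end{proof}

\section{Concluding remarks}

For zig-zag and free boundaries, the physical analogy extends to macroscopic defects and becomes asymptotically exact once the fluctuations of the field are included. The term $1/16$ in Corollary \ref{cdent} comes from the mixed right angle that the dent removes, which suggests the same origin for the exponent in \eqref{e11}.

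The dent of \cite{dent} is not itself covered by Theorem \ref{tmain}, because it has constrained sides along lattice lines, and these create frozen regions. Extending the theorem to such sides remains open. So does the evaluation of the constant $C$, which we expect to be a product of local factors, one for each corner and gap.

\end{document}
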